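\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\begin{trivlist}\item[]{\it #1.}}{\hfill$\square$\end{trivlist}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PC}{\mathrm{PC}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Jac}{\mathrm{Jac}\,}

\title{Topological rigidity of bifurcating holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

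\begin{abstract}
We study topological conjugacies between holomorphic maps of several variables. The main result is the following.

{\it Let $k\geq 2$. Consider the space of endomorphisms of $\P^k$ of a given degree $d\geq 2$, or a space of polynomial-like maps of $\C^k$ of large topological degree. Let $f$ be a Baire generic element of the bifurcation locus and let $J$ be the support of its equilibrium measure. Let $h$ be a homeomorphism, defined near $J$, which conjugates $f$ to a holomorphic map $g$.
\begin{enumerate}
\item The restriction of $h$ to $J$ extends to a holomorphic or antiholomorphic conjugacy.
\item If $f$ and $g$ are endomorphisms of $\P^k$, this conjugacy is projective, up to complex conjugation.
\item If $f$ is polynomial-like, $g$ cannot be a polynomial or rational map, of any degree.
\end{enumerate}}
Thus a generic map is either stable or topologically rigid, and the straightening theorem of Douady and Hubbard fails generically on the whole bifurcation locus.
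\end{abstract}

\noindent{\bf Key words:} polynomial-like map, straightening, topological rigidity, bifurcation, postcritical set.\\
{\bf Mathematics classification:} 37F80, 37F46, 32H50, 37C15.

\section{Introduction}

In one variable, the topological type of a holomorphic map seldom determines the map. The measurable Riemann mapping theorem produces large families of conjugate rational maps \cite{MSS,McS}. It also gives the straightening theorem: every polynomial-like map is conjugate, near its filled Julia set, to a polynomial \cite{DH}.

Dinh and Sibony \cite{DS1} developed the theory of polynomial-like maps in any dimension without this tool. They considered it unlikely that straightening survives in dimension $k\geq2$. In \cite[Section 2]{DS2} they gave an example, based on the orbit of the exceptional set, which is not conjugate to a polynomial map with the same topological degree and attracting infinity. The example does not say how common the failure is, nor what takes the place of quasiconformal deformations.

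A theory of stability is now available. It is due to Berteloot, Bianchi and Dupont \cite{BBD} for endomorphisms of $\P^k$ and to Bianchi \cite{Bi} for polynomial-like maps of large topological degree. For $\P^k$ with $k\geq2$ the bifurcation locus has interior points, by Dujardin \cite{Du}; see also \cite{BT,Ta}. Gauthier, Taflin and Vigny \cite{GTV} used blenders to construct open sets in the support of the bifurcation measure. They also proved that the eigenvalues of the cycles determine a general endomorphism up to finitely many choices. These results concern holomorphic families and holomorphic invariants.

In this paper we ask what a single homeomorphism can do. We prove that in dimension $k\geq2$ bifurcation forces rigidity. For a generic map $f$ of the bifurcation locus, any topological conjugacy with a holomorphic map, defined near the Julia set $J$, is holomorphic or antiholomorphic on $J$. Nothing is assumed about the regularity of the conjugacy or about the second map. In particular, the endomorphisms of $\P^k$ topologically conjugate to $f$ are the projective conjugates of $f$ and of $\bar f$. In the polynomial-like case, $f$ has no algebraic model. The theorem holds in every degree and near every bifurcating parameter, and the proof needs neither a blender nor a lower bound on the size of $J$. The precise statement is Theorem \ref{main}.

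The reason is that the critical set is a hypersurface, and that a conjugacy preserves it. Near a repelling point, the iterates of this hypersurface accumulate on strong unstable leaves. A homoclinic orbit turns these leaves and makes them cross. The conjugacy has to send the resulting web to a web of complex hypersurfaces, and this leaves it no freedom on $J$.

Section 2 contains this local argument. Its starting point is related to three classical ideas: the dependence of unstable manifolds on prehistories as an obstruction to structural stability (Przytycki \cite{Pr}), the moduli of Palis \cite{Pa}, and the use of a dense group of multipliers in Ilyashenko's rigidity theorem for foliations \cite{Il}.

In Section 3 we show that the local hypotheses hold generically on the bifurcation locus. For polynomial-like maps many perturbations are available. For $\P^k$ we use the irreducibility theorems of Fakhruddin \cite{Fa} and Gorbovickis--Taflin \cite{GT}, and we have to exclude invariant foliations defined only near $J$. We do this with a continuation lemma based on the inverse branches of Briend and Duval \cite{BD}. The same lemma makes the conjugacy global; see \cite{BE} for such a statement in one variable and \cite[Section 3]{GTV} for a related one. The last subsection gives examples and describes the limits of the result.

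\section{Repelling points}

This section is local. We compare two complex structures near a repelling fixed point. If they have enough hypersurfaces in common, we show that they agree on the Julia set.

\subsection{Two complex structures}

Let $k\geq2$. We write $x=(x_1,x')\in\C\times\C^{k-1}$, and $e_1$ is the first vector of the standard basis. For $\lambda\in(\C^*)^k$, let $A$ be the diagonal matrix with entries $\lambda_i$.

\begin{definition}\rm
We call $\lambda$ {\it typical} if $1<|\lambda_1|<\cdots<|\lambda_k|$, the numbers $\log|\lambda_i|$ are linearly independent over $\Q$, $\lambda_1\notin\R$, and $\lambda_1$ generates a dense subgroup of the torus $\C^*/\lambda_k^{\Z}$. An invertible holomorphic germ $\chi$ at $0\in\C^k$ is {\it twisted} if no coordinate of $\chi(0)$ and no entry of $D\chi(0)$ vanishes.
\end{definition}

The word is borrowed from the twisting condition of Bonatti and Viana \cite{BV}. Up to the order of the coordinates, typical $\lambda$ are residual in $\{|\lambda_i|>1\}$. For typical $\lambda$, the monomials $\lambda^I$ have distinct moduli. So a non-zero convergent power series $\Xi$ has a dominant term at $(\lambda_1^{-n},\ldots,\lambda_k^{-n})$, and
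\begin{equation}\label{dom}
\Xi(\lambda_1^{-n},\ldots,\lambda_k^{-n})\neq0\quad\mbox{for all large }n.
\end{equation}

Let $D$ be a polydisc centered at $0$ and let $H:D\to\C^k$ be continuous and injective, with $H(0)=0$. Then $H$ is open and defines a second complex structure on $D$. The terms $H$-holomorphic, $H$-analytic, $H$-smooth and $H$-transverse refer to this structure. For $N\subset D$ open, let $\F(N)$ be the set of uniform limits on $N$ of holomorphic functions whose zero sets are $H$-analytic.

\begin{theorem}\label{local}
Let $\lambda$ be typical, let $N\subset D$ be a polydisc centered at $0$, and let $\chi:N\to D$ be holomorphic, injective and twisted at $0$. Let $S\subset D$ contain $0$. Assume that
\begin{enumerate}
\item $A^{-1}$ and $\chi$ are $H$-holomorphic;
\item $A^{-1}S\subset S$ and $\chi(S\cap N)\subset S$;
\item $x_1-c\in\F(D)$ for every $c\in\Sigma:=x_1(S)$.
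\end{enumerate}
Then, near $0$, the restriction of $H$ to $S$ extends to an invertible holomorphic or antiholomorphic germ.
\end{theorem}

\subsection{Limits of hypersurfaces}

A limit of analytic sets need not be analytic, and we have no bound on the volumes for the second structure. A transverse disc will take the place of such a bound.

\begin{lemma}\label{limit}
Let $y_1,\ldots,y_k\in\F(N)$ form a system of coordinates centered at $0$.
\begin{enumerate}
\item There are a ball $B$ centered at $0$, a vector $v$ and $\epsilon>0$ with the following property. If $\varphi\in\F(N)$ and $\sup_N|\varphi-y_1|<\epsilon$, then $H(\{\varphi=0\})\cap B=\{s=0\}$ for a holomorphic function $s:B\to\overline\D$ such that $ds(v)=-1$ on $\{s=0\}$.
\item The hypersurfaces $\{y_i=0\}$ are $H$-smooth and $H$-transverse at $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the coordinates $y$. Choose polydiscs $P=\{\max|y_i|<3r\}$ and $P'\Subset N$, and a ball $B_0$, with $H(P)\Subset B_0\Subset H(P')$. Let $\Delta_0$ be the disc $\{|y_1|\leq r,\ y_2=\cdots=y_k=0\}$. For $\epsilon<r/2$ small, $\{\varphi=0\}$ is a graph close to $\{y_1=0\}$ in $P'$.

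Suppose first that this graph is $H$-analytic. Being a topological manifold of dimension $2k-2$, it is an $H$-hypersurface. Let $w$ be a reduced equation of its image in $B_0$. The first homology group of $P\setminus\{\varphi=0\}$ is $\Z$, generated by $\partial\Delta_0$. The function $w\circ H$ has index $1$ along a small loop around an $H$-smooth point of the graph. Hence it has index $\pm1$ along $\partial\Delta_0$.

Choose $\rho>0$ so that the $3\rho$-neighbourhoods of $H(\Delta_0)$ and $H(\partial\Delta_0)$ lie in $H(P)$ and $H(P\cap\{|y_1|>r/2\})$ respectively. Fix holomorphic functions $\varphi_2,\ldots,\varphi_k$, very close to $y_2,\ldots,y_k$, with $H$-analytic zero sets. Their common zeros in $P$ form an $H$-analytic curve homeomorphic to a disc, so its normalization is a homeomorphism. Let $\Delta_1$ be the part of this curve where $|y_1|\leq r$. Uniformization gives a homeomorphism $\theta:\overline\D\to H(\Delta_1)$, holomorphic in $\D$. We can assume that $|\theta(0)|<\rho$, and that $\theta(\overline\D)$ and $\theta(\partial\D)$ are within $\rho$ of $H(\Delta_0)$ and $H(\partial\Delta_0)$.

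Put $B=\{|z|<\rho\}$, $v=\theta'(0)$, and $\theta_z=\theta-\theta(0)+z$ for $z\in B$. The boundary of $\theta_z$ is homotopic to $H(\partial\Delta_0)$ in $H(P\cap\{|y_1|>r/2\})$. So $w\circ\theta_z$ has exactly one zero $s(z)\in\D$, and this zero is simple. The function $s$ is holomorphic, and $s(z)=0$ if and only if $w(z)=0$. Differentiating $w(\theta_z(s(z)))=0$ at such a point gives $dw(v)\,ds+dw=0$, with $dw(v)\neq0$. Thus $ds(v)=-1$.

In general $\varphi=\lim\psi_n$, where the $\psi_n$ have $H$-analytic zero sets. We can assume that the corresponding functions $s_n$ converge to some $s$. A point of $H(\{\varphi=0\})\cap B$ is a limit of zeros of the $s_n$, so $s=0$ and $ds(v)=-1$ there. Conversely, if $s(z)=0$, the points $\theta_z(s_n(z))\in H(\{\psi_n=0\})$ tend to $z$. This proves 1.

By symmetry all the $\{y_i=0\}$ are $H$-smooth near $0$. We can now shrink $N$ and repeat the construction with $\varphi_i=y_i$. The vector $v$ is then tangent to $H(\{y_i=0\})$ for $i\geq2$ and transverse to $H(\{y_1=0\})$. The same holds after permuting the indices, which proves 2.
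\end{proof}

\subsection{Rigidity at a twisted point}

Assume the hypotheses of Theorem \ref{local}. Put $a=\chi(0)\in S$, $W_c=\{x_1=c\}\cap D$ and
$$\beta_j=(x_1-a_1)\circ\chi\circ A^{-j},\qquad 0\leq j\leq k-1.$$
The functions $x_1$ and $\beta_j$ belong to $\F(N)$. At $0$ we have $d\beta_j=\sum_i\xi_i\lambda_i^{-j}dx_i$, where $(\xi_i)$ is the first row of $D\chi(0)$. By Vandermonde's formula, $(\beta_0,\ldots,\beta_{k-1})$ is a system of coordinates at $0$, and so is $(x_i,\beta_0,\ldots,\beta_{k-2})$ for each $i$. Lemma \ref{limit} applies to the first system, and to the second with $i=1$. In particular
$$\Delta=\{\beta_0=\cdots=\beta_{k-2}=0\}$$
is, near $0$, a smooth curve for both structures. Its tangent vector at $0$ has no zero coordinate.

\begin{lemma}\label{koenigs}
There are an $H$-holomorphic submersion $u:D\to\C$ and a number $\nu$ such that $\{u=0\}=W_0$ and $u\circ A^{-1}=u/\nu$. Moreover $u$ is constant on $W_c$ for each $c\in\Sigma$.
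\end{lemma}

\begin{proof}
The holomorphic maps $HA^{-n}H^{-1}$ converge uniformly to $0$ near $0$. By Cauchy's estimates the convergence is exponential. Let $s$ be a reduced $H$-equation of $W_0$ near $0$. Then $s\circ A^{-1}=\nu^{-1}e^{\psi}s$ with $\psi(0)=0$. The function $u=s\exp\sum_{n\geq0}\psi\circ A^{-n}$ satisfies $u\circ A^{-1}=u/\nu$, and this relation extends it to $D$.

Let $c\in\Sigma\setminus\{0\}$ and $x,y\in W_c$. Apply Lemma \ref{limit}(1) to $x_1-c\lambda_1^{-n}$, and then the implicit function theorem. For large $n$, the part of $H(W_{c\lambda_1^{-n}})$ in a fixed neighbourhood of $0$ is a graph over a fixed ball of $\C^{k-1}$. We can assume that $|u|<1$ there. On this graph $-\log|u|$ is positive and pluriharmonic, and its value at $A^{-n}x$ is $O(n)$. The points $H(A^{-n}x)$ and $H(A^{-n}y)$ are $O(\kappa^n)$ for some $\kappa<1$. Harnack's inequality gives
$$\log\frac{|u(x)|}{|u(y)|}=\log\frac{|u(A^{-n}x)|}{|u(A^{-n}y)|}=O(n\kappa^n).$$
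So $|u|$ is constant on the connected $H$-submanifold $W_c$, and therefore so is $u$.
\end{proof}

Put $\tilde\beta_j=(u-u(a))\circ\chi\circ A^{-j}$. This is an $H$-holomorphic submersion which vanishes on $\{\beta_j=0\}$, so near $0$ it is a reduced $H$-equation of this hypersurface. By Lemma \ref{limit}(2), $(\tilde\beta_0,\ldots,\tilde\beta_{k-1})$ is a system of $H$-coordinates at $0$, and each of $u$ and $\tilde\beta_{k-1}$ is an $H$-coordinate on $\Delta$.

\begin{lemma}\label{theta}
There is a homeomorphism $\Theta$ of $\C$, restricting to a group automorphism of $\C^*$, such that $\Theta(\lambda_1)=\nu$ and, after multiplying $u$ by a constant:
\begin{enumerate}
\item $u=\Theta(c)$ on $W_c$ for every $c\in\Sigma$;
\item if $p_n,p'_n\in\Delta\setminus\{0\}$ tend to $0$ and $x_1(p_n)/x_1(p'_n)\to z\in\C^*$, then $u(p_n)/u(p_n')\to\Theta(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
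Let $\delta(w)$ be the point of $\Delta$ where $x_1=w$, and put $\eta=u\circ\delta$. We first construct constants $\rho_m$, $\nu'$ and a homeomorphism $\Theta$ of $\C$ fixing $0$ such that, locally uniformly,
\begin{equation}\label{scale}
\rho_m\,\eta(\lambda_k^{-m}w)\longrightarrow\Theta(w),\qquad\Theta(\lambda_kw)=\nu'\Theta(w).
\end{equation}

The maps $\Psi_m(w)=A^m\delta(\lambda_k^{-m}w)$ converge to $\Psi(w)=(0,\ldots,0,\tau w)$ with $\tau\neq0$. Their images are $H$-smooth curves. Fix a small $r>0$. The function $\beta_0\circ\Psi$ has a simple zero at $0$. As in the proof of Lemma \ref{limit}, $\tilde\beta_0\circ\Psi$ has index $\pm1$ along $|w|=r$. Its modulus there is larger than some $\rho>0$. The same holds for $\Psi_m$ when $m$ is large. By the argument principle, $\tilde\beta_0$ takes each value $\zeta$ with $|\zeta|<\rho$ exactly once on $\Psi_m(\{|w|<r\})$, at a point $\gamma_m(\zeta)$. The maps $\gamma_m$ are $H$-holomorphic and form a normal family.

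A limit $\gamma$ takes its values in the last axis and satisfies $\gamma(0)=0$ and $\tilde\beta_0\circ\gamma=\mathrm{id}$. By invariance of domain it parametrizes a neighbourhood of $0$ in the axis. So the limit is unique and $\gamma_m\to\gamma$. Define holomorphic functions near $0$ by
$$A^{-1}\circ\gamma_{m+1}=\gamma_m\circ T_m,\qquad A^{-1}\circ\gamma=\gamma\circ T.$$
Then $T_m\to T$, and $0$ is an attracting fixed point of the injective map $T$. Let $1/\nu'$ be its multiplier.

The functions $K_m=\rho_m\,u\circ A^{-m}\circ\gamma_m$ are univalent on $\{|\zeta|<\rho\}$. We choose $\rho_m$ so that $K'_m(0)=1$. Then $K_{m+1}=K_m\circ T_m/T_m'(0)$, and $\rho_{m+1}/\rho_m\to\nu'$. By Koebe's theorem, the $K_m$ form a normal family and $K_m(\zeta)=\zeta+O(\zeta^2)$ uniformly. Iterating the last relation $j$ times, we see that every limit $K$ satisfies $K=\nu'^j\big(T^j+O(|T^j|^2)\big)$ near $0$. Hence $K_m$ converges to the Koenigs function $K$ of $T$. For small $w$,
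$$\rho_m\,\eta(\lambda_k^{-m}w)=K_m(\tilde\beta_0(\Psi_m(w)))\longrightarrow K(\tilde\beta_0(\Psi(w)))=:\Theta(w).$$
This $\Theta$ is a local homeomorphism with $\Theta(w/\lambda_k)=\Theta(w)/\nu'$. The functional equation extends $\Theta$, and the convergence, to all of $\C$. This proves (\ref{scale}).

Let $w\in\C^*$. Since $\lambda$ is typical, $\lambda_1^{-n}\lambda_k^m\to w$ along a sequence of pairs with $n,m\to+\infty$. For $c\in\Sigma\setminus\{0\}$ we have $\eta(\lambda_1^{-n}c)=\nu^{-n}u(W_c)$. By (\ref{scale}), $\rho_m\nu^{-n}u(W_c)\to\Theta(cw)$. Therefore
\begin{equation}\label{indep}
\Theta(cw)/u(W_c)\ \mbox{ does not depend on }c\in\Sigma\setminus\{0\}.
\end{equation}
Taking $c=a_1$ and $c=a_1/\lambda_1$, we get $\Theta(\lambda_1w)=\nu\Theta(w)$. So $\Theta(zw)/\Theta(w)$ is independent of $w$ for $z$ in the dense group generated by $\lambda_1$ and $\lambda_k$, hence for all $z\in\C^*$. Multiply the $\rho_m$ by a constant so that $\Theta(1)=1$. Then $\Theta$ is multiplicative. Property 1 is (\ref{indep}) with $w=1$, and property 2 follows from (\ref{scale}).
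\end{proof}

\begin{proof}[End of the proof of Theorem \ref{local}]
A continuous automorphism of $\C^*$ is a real analytic diffeomorphism. So
$$\Theta(a_1+s)-\Theta(a_1)=\alpha s+\alpha'\bar s+o(s),\qquad|\alpha|\neq|\alpha'|.$$
Put $s_n=\beta_0(A^{-n}a)$. Then $a_1+s_n\in\Sigma$ and $s_n\sim\xi_1a_1\lambda_1^{-n}$. Let $p_n$ be the point of $\Delta$ where $\beta_{k-1}=s_n$. By Lemma \ref{theta}(1),
$$\tilde\beta_{k-1}(p_n)=\alpha s_n+\alpha'\bar s_n+o(s_n).$$
Both $x_1$ and $\beta_{k-1}$ are coordinates on $\Delta$, so $x_1(p_{n-1})/x_1(p_n)\to\lambda_1$. Both $u$ and $\tilde\beta_{k-1}$ are $H$-coordinates on $\Delta$, so Lemma \ref{theta}(2) gives $\tilde\beta_{k-1}(p_{n-1})/\tilde\beta_{k-1}(p_n)\to\nu$. This means that
$$\alpha(\lambda_1-\nu)+\alpha'(\bar\lambda_1-\nu)\,\bar s_n/s_n\longrightarrow0.$$
As $\lambda_1$ is not real, $\bar s_n/s_n$ has no limit. Hence $\alpha(\lambda_1-\nu)=\alpha'(\bar\lambda_1-\nu)=0$, and so $\alpha\alpha'=0$. The differential of the automorphism $\Theta$ is therefore $\C$-linear or antilinear, at one point and so everywhere. Since $\Theta(0)=0$, we have $\Theta(z)=z$ or $\Theta(z)=\bar z$.

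In the first case $u=x_1$ on $S$. Then $\tilde\beta_j=\beta_j$ on $S\cap N$ for every $j$. With $\beta=(\beta_j)$ and $\tilde\beta=(\tilde\beta_j)$, the invertible holomorphic germ $(\tilde\beta\circ H^{-1})^{-1}\circ\beta$ agrees with $H$ on $S$. In the second case we replace $\beta$ by $\bar\beta$.
\end{proof}

\section{Generic bifurcating maps}

We now show that a generic bifurcating map has a periodic point to which Theorem \ref{local} applies, whatever the conjugacy. We need three things: typical eigenvalues, a twisted homoclinic branch, and postcritical hypersurfaces close to the leaves $\{x_1=c\}$.

\subsection{Some definitions}

Throughout, $k\geq2$ and $\Lambda$ is one of the following spaces.

{\it The projective case.} $\Lambda=\End_d(\P^k)$ is the space of holomorphic endomorphisms of $\P^k$ of degree $d\geq2$.

{\it The polynomial-like case.} Fix a bounded convex domain $V\subset\C^k$ and an open set $U_0\Subset V$. Consider the separable Banach space of continuous maps $f:\overline U_0\to\C^k$ which are holomorphic in $U_0$. If $f(\partial U_0)\cap\overline V=\emptyset$, then $f$ is proper from $U=f^{-1}(V)$ to $V$. Let $\Lambda$ be the set of such maps for which $U$ is connected, the topological degree is at least $2$, and plurisubharmonic functions are integrable for the equilibrium measure. The last condition is called PLB in \cite{DS1} and is equivalent to large topological degree \cite{DS2}. The set $\Lambda$ is open \cite{DS1}. After a slight shrinking of $V$, every polynomial-like map of large topological degree in the sense of \cite{Bi} lies in such a space.

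For $f\in\Lambda$, let $\mu$ be the equilibrium measure, $J$ its support and $C$ the critical set. Let $\PC_n$ be the set of critical values of $f^n$, and $\PC=\bigcup\PC_n$. The points of $\PC$ are called {\it postcritical}. Locally, the condition $z\in\PC_n$ is the vanishing of a holomorphic function of $(f,z)$, namely the product of the Jacobians of $f^n$ at the preimages of $z$. We use the following facts from \cite{BD,DS1,DS2}.
\begin{itemize}
\item $J$ is totally invariant and $\mu$ has no mass on pluripolar sets. So no open piece of $J$ lies in a proper analytic set.
\item Repelling cycles contained in $J$ are dense in $J$. The preimages of a point outside $\PC$ equidistribute towards $\mu$. In the projective case this holds for every point outside a totally invariant proper algebraic set, the {\it exceptional set}.
\item $J$ depends lower semicontinuously on $f$. Hence a repelling cycle in $J$ stays in $J$ under small perturbations.
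\item The sum $L(f)$ of the Lyapunov exponents of $\mu$ is plurisubharmonic and positive.
\end{itemize}

\begin{definition}\rm
The {\it bifurcation locus} $\B$ is the complement of the largest open subset of $\Lambda$ on which $L$ is pluriharmonic. The maps outside $\B$ are {\it stable}. A property holds for a {\it generic} $f\in\B$ if it holds on a countable intersection of dense open subsets of the Baire space $\B$.
\end{definition}

A parameter in a holomorphic family is {\it Misiurewicz} if some repelling periodic point of $J$ lies in some $\PC_n$, and this relation does not persist for all nearby parameters. In a finite dimensional family, the support of $dd^cL$ is the closure of the set of Misiurewicz parameters. This is \cite[Theorem 1.6]{BBD} and \cite[Theorems A and C]{Bi}. Applying it to discs in $\Lambda$, we see that $\B$ is the closure of the set of Misiurewicz maps.

\begin{theorem}\label{main}
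A generic $f\in\B$ has the following property. Let $h$ be a homeomorphism from a neighbourhood of $J$ onto an open subset of a complex manifold, such that $g=h\circ f\circ h^{-1}$ is holomorphic near $h(J)$.
\begin{enumerate}
\item There is a holomorphic or antiholomorphic diffeomorphism $\Phi$ between neighbourhoods of $J$ and $h(J)$ such that $\Phi=h$ on $J$ and $\Phi\circ f=g\circ\Phi$.
\item In the projective case, if $g$ is the restriction of an endomorphism of $\P^k$, then $\Phi$ or $\bar\Phi$ extends to an element of $\mathrm{PGL}_{k+1}(\C)$.
\item In the polynomial-like case, $g$ is not the restriction of a rational self-map of an algebraic variety. In particular it is not a polynomial map.
\end{enumerate}
\end{theorem}

\subsection{Cycles and critical points}

\begin{lemma}\label{thin}
Let $\Lambda_0$ be a finite dimensional submanifold of $\Lambda$ and let $f_0$ be Misiurewicz in $\Lambda_0$. Then no neighbourhood of $f_0$ in $\B\cap\Lambda_0$ is a pluripolar subset of $\Lambda_0$. Consequently, a proper analytic subset of a connected open set of $\Lambda$ meets $\B$ in a nowhere dense subset of $\B$.
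\end{lemma}

\begin{proof}
On $\Lambda_0$, the support of $dd^cL$ contains $f_0$ and is contained in $\B$. Since $L$ is locally bounded, $dd^cL$ has no mass on pluripolar sets. For the second assertion, take for $\Lambda_0$ a disc through a Misiurewicz map, along which the relation does not persist and which is not contained in the analytic set.
\end{proof}

\begin{proposition}\label{general}
The maps with reduced critical divisor are dense in $\Lambda$, and so are the maps without postcritical periodic points. A generic $f\in\B$ has the following properties.
\begin{enumerate}
\item No periodic point is postcritical. The iterated preimages of any point of $J$ are dense in $J$.
\item For two distinct repelling cycles of periods at least $2$, the $2k$ eigenvalues are multiplicatively independent and define, near $f$, a holomorphic submersion into $\C^{2k}$.
\item In the projective case, the critical divisor is reduced and irreducible, and the exceptional set is empty.
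\item In the polynomial-like case, the Jacobians of the repelling cycles are algebraically independent over $\Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it The projective case.} Let $\hat f$ be a lift of $f$ to $\C^{k+1}$. For $z\neq0$, the linear map $\hat f\mapsto D\hat f(z)$ is onto the space of matrices. So for general $f$, the map $z\mapsto D\hat f(z)$ is transverse to the stratification by the rank. The critical divisor is then reduced and its singular set has codimension at least $4$ in $\P^k$. Hence it is irreducible.

By \cite[Theorem 1.2 and Section 3]{Fa}, for $f$ outside countably many proper subvarieties, no critical point is preperiodic and every proper periodic subvariety is finite. A finite totally invariant set consists of periodic critical points, so the exceptional set is empty. With Lemma \ref{thin} this gives 1 and 3.

By \cite[Theorem 1.6]{GT}, the variety of endomorphisms with two marked periodic points, of given periods $n,n'$ and in different cycles, is irreducible. It is therefore enough to find one of its points where the eigenvalues are simple and define a submersion. Multiplicative independence then follows from Lemma \ref{thin}.

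Take $f=(z_i^d+c_i)_i$ with general $c_i$. Mark a point $a$ whose coordinate $a_1$ has period $n$, the others being fixed. Mark a point $a'$ whose coordinate $a'_2$ has period $n'$, the others being fixed. We choose the fixed point $a_2$ different from the mean of the cycle of $a_2'$, and the fixed point $a'_1$ different from the mean of the cycle of $a_1$. Add $t+t'z_l$ to the $i$-th component of $f$, where $l=2$ if $i=1$ and $l=1$ otherwise. The map stays triangular, and only the $i$-th eigenvalue of each cycle changes. Its derivative in $t$ is not zero, because the multipliers of $z^d+c$ are not constant. On each of the two cycles, either $z_l$ or $z_i$ is constant. By cyclic symmetry, the derivative in $t'$ is the derivative in $t$ multiplied by the mean of $z_l$ on the cycle. The two means differ, so the $i$-th eigenvalues of the two cycles vary independently. This proves 2.

{\it The polynomial-like case.} By Sard's theorem, $f+M$ has a reduced critical divisor for almost every small linear map $M$. Adding polynomial maps to $f$, we can vary its $1$-jets freely at finitely many points. So the differentials along finitely many repelling cycles define a submersion. Properties 2 and 4 follow from Lemma \ref{thin} and the separability of $\Lambda$.

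Let $Z_n$ be the set of maps having a critical point $z$ in the filled Julia set, such that the list $z,f(z),\ldots,f^n(z)$ has a repetition or contains $k+1$ critical points. This set is closed. Let $\Lambda_0$ be a finite dimensional affine slice of $\Lambda$ whose direction contains all polynomial maps of degree at most $2n+1$. We claim that the corresponding pairs $(f,z)$, with $f\in\Lambda_0$, lie locally in analytic sets of codimension at least $k+1$. Suppose that the first repetition is $f^j(z)=f^i(z)$ with $i<j$. Keeping $z,\ldots,f^{j-1}(z)$ fixed, we can still vary $f(f^{j-1}(z))$ and $Df(z)$ freely, which gives $k+1$ independent conditions. If there is no repetition, we keep the list fixed and vary $Df$ at the $k+1$ critical points. This proves the claim.

So $Z_n\cap\Lambda_0$ is pluripolar. Hence $Z_n$ is nowhere dense in $\Lambda$ and, by Lemma \ref{thin}, in $\B$. If $f\notin\bigcup Z_n$, no periodic point is postcritical and each orbit in $J$ contains at most $k$ critical points. Given $z\in J$, choose an orbit segment ending at $z$ with the largest possible number of critical points. Its initial point is not postcritical, so its iterated preimages are dense in $J$. This proves 1.
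\end{proof}

In particular, a repelling periodic point is never persistently postcritical in $\Lambda$. If such a point lies in $J\cap\PC$, the map is Misiurewicz.

\begin{proposition}\label{free}
Every open set meeting $\B$ contains an open set $O$ meeting $\B$ with the following property. There is a repelling periodic point $q=q(f)\in J$, holomorphic in $f\in O$, with holomorphic eigenvalues $\lambda(f)\in\C^k$. Put
$$\M=\{f\in O:\ q(f)\in\PC\}\subset\B.$$
Then $\lambda(O'\cap\M)$ has non-empty interior for every open set $O'\subset O$ meeting $\B$.
\end{proposition}

\begin{proof}
Start near a generic map of $\B$ and take two repelling points $q,q^*\in J$ as in Proposition \ref{general}(2). Let $\lambda^*$ and $\M^*$ be the objects attached to $q^*$. We show that for each $O'$ meeting $\B$, one of the sets $\lambda(O'\cap\M)$ and $\lambda^*(O'\cap\M^*)$ has interior points. This is enough: if the conclusion fails for $q$ on some $O'$, it holds for $q^*$ with $O=O'$.

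Take a Misiurewicz map in $O'$, with relation $p(f)\in\PC_m$. Write this relation as $w(f)=0$, where $w(f)=E(f,p(f))$ and $E$ is a local equation of $\PC_m$. Nearby, $(\lambda,\lambda^*)$ is part of a system of product coordinates. The set $Z=\{w=0\}$ cannot be saturated for the fibres of both $\lambda$ and $\lambda^*$, since it would then be open. Say that $w$ does not vanish identically on the fibre of $\lambda$ through $f_1\in Z$. Choose in this fibre a small disc on which $f_1$ is the only zero of $w$. By Hurwitz's theorem, $w$ also has zeros on the parallel discs in all nearby fibres.

If $Z\subset\M$ near $f_1$, we are done. Otherwise we move $f_1$ slightly in $Z$ so that $q(f_1)\notin\PC$. Then $q(f)$ has a preimage close to $p(f)$ which depends holomorphically on $f$ near $f_1$. Pulling it back by the inverse branch fixing $p(f)$, we get preimages $y_n(f)$ of $q(f)$ which converge uniformly to $p(f)$. The functions $E(f,y_n(f))$ converge to $w$, and their zeros belong to $\M$. For large $n$ they vanish somewhere on each of the parallel discs.
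\end{proof}

We fix such $O$ and $q$; the property is kept when $O$ is shrunk. For a generic $f\in O\cap\B$ the eigenvalues are typical, up to their order. Shrinking $O$ around such a map, we can assume that $|\lambda_1|<\cdots<|\lambda_k|$ and that there is no resonance on $O$. Let $n_0$ be the period of $q$ and $F=f^{n_0}$. Poincar\'e's theorem gives a chart $\sigma$, defined near the closure of the unit polydisc $D$ and holomorphic in $f$, with
$$\sigma(0)=q,\qquad F\circ\sigma\circ A^{-1}=\sigma.$$
Put $S=\sigma^{-1}(J)\cap D$. A {\it homoclinic branch} is a germ $\chi$ at $0$ such that $\chi(0)\in D$ and $F^n\circ\sigma\circ\chi=\sigma$ for some $n$. Homoclinic branches are invertible, send $S$ into $S$, and persist under small perturbations of $f$. If $\chi$ and $\chi'$ are homoclinic branches, so is $\chi\circ A^{-n}\circ\chi'$ for large $n$. When $q\notin\PC$, the points $\chi(0)$ are dense in $S$.

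\subsection{Continuation from the Julia set}

The next lemma is needed only in the projective case. We write $\Omega^p$ for the bundle of $p$-forms and $\mathrm{Sym}^m$ for symmetric powers.

\begin{lemma}\label{cont}
Let $F$ be an endomorphism of $\P^k$ with empty exceptional set. Let $q\in J\setminus\PC$ be a repelling fixed point and $N$ a neighbourhood of $q$. Consider on $N$ an object $s$ of one of the following kinds, where $\tau$ denotes any local inverse branch of an iterate $F^n$ with values in $N$.
\begin{enumerate}
\item[\rm(a)] A holomorphic map into $\P^k$. We fix an endomorphism $G$ of $\P^k$ and put $\tau^\star s=G^n\circ s\circ\tau$.
\item[\rm(b)] A holomorphic line subbundle of $\mathrm{Sym}^m\Omega^p$. We put $\tau^\star s=\tau^*s$.
\end{enumerate}
Assume that $\tau^\star s=s$ for all such germs $\tau$ at $q$. Then the germ of $s$ at $q$ extends to $\P^k$. In case {\rm(a)} the extension is holomorphic and $s\circ F=G\circ s$. In case {\rm(b)} it is meromorphic and $F^*s=s$.
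\end{lemma}

\begin{proof}
Let $d_t$ be the topological degree of $F$. Choose a ball $N'\Subset N$ around $q$ and $\epsilon>0$ with $\mu(N')>3\epsilon$. The lemma of Briend and Duval \cite[Section 1]{BD} gives an integer $\ell$ with the following property. Take a compact topological disc which avoids $\PC_\ell$, in a line not contained in $\PC$. Then for large $n$, at least $(1-\epsilon)d_t^n$ inverse branches of $F^n$ are defined near this disc and send it to sets of diameter $o(1)$. We call these branches good. No line through $q$ is contained in $\PC$.

Let $z\notin\PC_\ell\cup\{q\}$. Join $q$ to $z$ by a simple arc $\gamma$ which lies in the line $(qz)$ and avoids $\PC_\ell$, and thicken it to a disc. The preimages of $q$ equidistribute. So for large $n$, more than $2\epsilon d_t^n$ good branches $\tau$ send $q$ into $N'$, and hence send $\gamma$ into a fixed compact subset of $N$. For each of them, $\tau^\star s$ is the analytic continuation of $s$ along $\gamma$.

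Let $\gamma'$ be another such arc. Since $z$ has at most $d_t^n$ preimages, one of these branches has the same germ at $z$ as a good branch $\tau'$ along $\gamma'$. Then $\tau'(\gamma')\subset N$, and $\tau'^\star s$ is the continuation of $s$ along $\gamma'$. So the germ obtained at $z$ does not depend on the arc. A neighbourhood of $\gamma$ contains admissible arcs for all points close to $z$. We have thus extended $s$ holomorphically to $\P^k\setminus\PC_\ell$. The functional equation holds near $q$, hence wherever it makes sense.

Every point $z$ has a preimage $z'\notin\PC_\ell$ under some $F^n$, because the exceptional set is empty. Near $z'$, $F^n$ is a finite branched covering of a neighbourhood of $z$. In case (a), $s\circ F^n=G^n\circ s$ is holomorphic near $z'$. So $s$ is bounded in a chart near $z$, and extends. In case (b), let $r$ be a ratio of two coefficients of $s$ near $z$. The functional equation shows that $r\circ F^n$ is meromorphic near $z'$. Taking its trace, we see that $r$ is meromorphic near $z$.
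\end{proof}

\subsection{Twisted branches}

\begin{proposition}\label{twist}
Some $f\in O\cap\B$ has a twisted homoclinic branch.
\end{proposition}

\begin{proof}
We work with generic maps of $O\cap\B$. Let $\chi,\chi'$ be homoclinic branches with differentials $M,M'$ at $0$, and let $\chi_n=\chi\circ A^{-n}\circ\chi'$. The entry $(i,j)$ of $D\chi_n(0)$ is the value at $z=(\lambda_l^{-n})_l$ of a power series whose linear part is $\sum_lM_{il}M'_{lj}z_l$. By (\ref{dom}),
\begin{equation}\label{boole}
M_{il}M'_{lj}\neq0\mbox{ for some }l\quad\Longrightarrow\quad D\chi_n(0)_{ij}\neq0\mbox{ for large }n.
\end{equation}
Similarly, the $i$-th coordinate of $\chi_n(0)$ is non-zero for large $n$ if $M_{il}\chi'_l(0)\neq0$ for some $l$. It is therefore enough to find a branch $\chi$ such that $M$ has no zero entry: then $\chi_n$ is twisted, for any $\chi'$ with $\chi'(0)\neq0$.

{\it The polynomial-like case.} Take $\chi$ with $\chi(0)\neq0$ and put $b=\sigma(\chi(0))$. Let $Y$ be the closure of the homoclinic orbit of $b$, whose backward part tends to the cycle of $q$. It is a countable compact set in which $b$ is isolated. The matrix $M$ depends holomorphically on the restriction of $f$ to any neighbourhood of $Y$. Consider the variations of $f$ equal to $T(z-b)$ near $b$, with $T$ linear, and to $0$ near $Y\setminus\{b\}$. They produce all infinitesimal variations of $M$.

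Choose a linear form $\ell$ with $\ell(b)\notin\ell(Y\setminus\{b\})$. By Runge's theorem, these variations are uniform limits near $Y$ of maps $P(\ell(z))T(z-b)$ with $P$ a polynomial. So $f\mapsto M$ is a submersion on $\Lambda$ near $f$. By Lemma \ref{thin}, $M$ has no zero entry for a generic nearby map of $\B$.

{\it The projective case.} By (\ref{boole}) with $l=1$, it is enough to find a branch whose matrix has no zero in its first column, and another with no zero in its first row. Suppose that the first of these does not exist. Among the supports $E\subset\{1,\ldots,k\}$ of the first columns of the matrices $D\chi(0)$, let $\mathcal E$ be the family of those of maximal cardinality, which is less than $k$. For $E\in\mathcal E$ and $M=D\chi(0)$, put
$$E^*=\{i:\ M_{il}\neq0\mbox{ for some }l\in E\}.$$
Then $M\C^E\subset\C^{E^*}$, so $\#E^*\geq\#E$. By (\ref{boole}), $E^*$ is contained in the support of some first column. Hence $E^*\in\mathcal E$ and $M\C^E=\C^{E^*}$. If the second branch does not exist, we argue with the transposed matrices and pass to annihilators. In both cases we obtain a finite non-empty family of coordinate subspaces, of the same codimension $p$ with $1\leq p\leq k-1$, which is permuted by all the $D\chi(0)$.

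Each subspace is defined by a constant $p$-form. The product of these forms spans a line subbundle $s$ of $\mathrm{Sym}^m\Omega^p$ on $D$. If $x=\chi'(0)$ is close to $0$, then $D\chi(x)=D(\chi\circ\chi')(0)D\chi'(0)^{-1}$ permutes the subspaces. These points $x$ are dense in $S$ near $0$, so $\chi^*s=s$ for every homoclinic branch. By Lemma \ref{cont}, $\sigma_*s$ extends meromorphically to $\P^k$ and is invariant under $F$. Multiplying its pull-backs by $\mathrm{id},f,\ldots,f^{n_0-1}$ and changing $m$, we get a meromorphic line subbundle invariant under $f$. It is spanned by a section $\omega$ of $\mathrm{Sym}^m\Omega^p\otimes\mathcal O(e)$ whose zero set has codimension at least $2$. At a general point, $\omega$ is a product of $m$ non-zero $p$-forms.

At such a point choose $v_1\wedge\cdots\wedge v_p$ on which none of these forms vanishes. On the line tangent to $v_1$, the tangent bundle of $\P^k$ is $\mathcal O(2)\oplus\mathcal O(1)^{k-1}$, with $v_1\in\mathcal O(2)$. So $v_1\wedge\cdots\wedge v_p$ lies in the image of a morphism from $\mathcal O(p+1)$ to the $p$-th exterior power of this bundle. Evaluating $\omega$ on it gives a non-zero section of $\mathcal O(e-m(p+1))$. Thus
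\begin{equation}\label{degree}
e\geq m(p+1).
\end{equation}

On the other hand $f^*\omega=P\omega$, where $P$ is a homogeneous polynomial of degree $(d-1)e$ which vanishes only on $C$. The critical divisor is reduced, irreducible and of degree $(k+1)(d-1)$. So $P$ is a constant times the $j$-th power of the Jacobian, and $e=j(k+1)$. In other words, $\omega$ is a section of $\mathrm{Sym}^m\Omega^p\otimes(\Omega^k)^{-j}$, and its pull-back as a tensor is $c\,\omega$ for a constant $c$.

Take a repelling point of period $n\geq2$ where $\omega\neq0$, with eigenvalues $\nu_i$. There $\omega$ is an eigenvector, so $\prod\nu_i^{I_i-j}=c^n$ for some multi-index $I$ with $|I|=mp$. Do the same with a second cycle and eliminate $c$. Proposition \ref{general}(2) forces $I_i=j$ for all $i$. So $mp=kj$ and $e=(k+1)mp/k$. With (\ref{degree}) this gives $p\geq k$, a contradiction.
\end{proof}

We shrink $O$ so that this twisted branch, denoted by $\chi$ from now on, exists and is twisted for all $f\in O$.

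\subsection{The postcritical set}

\begin{definition}\rm
An {\it $\epsilon$-plaque} is a holomorphic graph $\Gamma=\{x_1=\xi(x')\}\subset D$ over $\D^{k-1}$ with the following property. For some $n$ and $m$, the map $f^m$ sends an open subset $P$ of $C$ homeomorphically onto $\sigma(A^{-n}\Gamma)$, and $P,f(P),\ldots,f^m(P)$ lie in the $\epsilon$-neighbourhood of $J$.
\end{definition}

\begin{proposition}\label{plaques}
Let $f$ be generic in $O\cap\B$. For every $b\in S$ and $\epsilon>0$ there is an $\epsilon$-plaque with $\sup|\xi-b_1|<\epsilon$.
\end{proposition}

We first make the postcritical set pass through $q$ transversally to the weakest direction.

\begin{lemma}\label{trans}
Every open set $O'\subset O$ meeting $\B$ contains a map $f$ with a critical point $c$ and an integer $m$ such that: $f^m(c)=q$, the differential of $\Jac f$ does not vanish at $c$, and $\sigma^{-1}\circ f^m$ embeds the germ of $C$ at $c$ onto a hypersurface transverse to $e_1$.
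\end{lemma}

\begin{proof}
By Proposition \ref{free}, there is $f_0\in O'\cap\M$ with typical eigenvalues. Let $c_0$ be a critical point with $f_0^m(c_0)=q(f_0)$. Choose a disc $(f_t)$ in $O'$ such that, for $t\neq0$, $q(f_t)\notin\PC_m$ and $\Jac f_t$ has no multiple factor near $c_0$. This is possible. By the density statements of Proposition \ref{general}, each condition fails only inside a proper analytic subset of a neighbourhood of $f_0$; for the second, use the discriminant of a Weierstrass polynomial of $\Jac f$.

Let $\mathcal C$ be the germ at $(0,c_0)$ of $\{(t,y):\Jac f_t(y)=0\}$. It has pure dimension $k$. The map $\pi(t,y)=\sigma_t^{-1}(f_t^m(y))$ has an isolated zero on $\mathcal C$, so it is a finite branched covering of a neighbourhood of $0$. The points where $d_y\Jac f_t=0$ form a nowhere dense analytic subset of $\mathcal C$. Let $w\neq0$ be a holomorphic germ which vanishes on the image of this subset and on the branch locus of $\pi$. Outside $\{w=0\}$, let $T_j(x)$ be the $t$-components of the local inverses of $\pi$. We have $dT_j\neq0$, since $t$ is a submersion on $\mathcal C$ where $d_y\Jac f_t\neq0$. By Cauchy's estimates $w\,dT_j$ is bounded. Therefore
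$$R(x,v)=w(x)\prod_j\big(w(x)\,dT_j(x)v\big)$$
is holomorphic in $x$ near $0$, is a homogeneous polynomial in $v$, and is not identically zero. Suppose that $R(x,v)\neq0$ and $t=T_j(x)$. Then $\sigma_t^{-1}\circ f_t^m$ embeds a smooth reduced piece of the critical set onto the hypersurface $\{T_j=t\}$, which is transverse to $v$ at $x$.

Write $R=\sum R_I$, where $R_I$ collects the monomials $x^\alpha v^\beta$ with $\alpha+\beta=I$. Among the non-zero $R_I$, let $R_{I_0}$ be the one for which $|\lambda(f_0)^I|$ is smallest. We claim that $f_0$ has a homoclinic branch $\chi^*$ with
\begin{equation}\label{nonzero}
R_{I_0}\big(\chi^*(0),D\chi^*(0)e_1\big)\neq0.
\end{equation}
Put $a=\chi(0)$ and $v_0=D\chi(0)e_1$. Neither has a zero coordinate. In $R_{I_0}$ the exponent $\alpha$ is determined by $\beta$, so $R_{I_0}(a,\cdot)\neq0$. With coordinatewise products, consider the power series
$$z\longmapsto R_{I_0}\big(\chi(za),D\chi(za)(zv_0)\big).$$
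Its homogeneous part of lowest degree is $R_{I_0}(a,D\chi(0)(zv_0))$, which is not zero. By (\ref{dom}), $\chi^*=\chi\circ A^{-j}\circ\chi$ satisfies (\ref{nonzero}) for large $j$.

Follow $\chi^*$ with $t$, and put $x_n(t)=A_t^{-n}\chi^*_t(0)$ and $v_n(t)=A_t^{-n}D\chi_t^*(0)e_1$. Uniformly for small $t$,
$$\lambda(f_t)^{nI_0}R(x_n(t),v_n(t))\longrightarrow R_{I_0}\big(\chi_t^*(0),D\chi_t^*(0)e_1\big)\neq0.$$
The function $\prod_j(t-T_j(x))$ is holomorphic and is a power of $t$ when $x=0$. By Hurwitz's theorem, it vanishes at $(t_n,x_n(t_n))$ for some $t_n\to0$. For $f=f_{t_n}$ with $n$ large, we get an embedded postcritical hypersurface through $x_n(t_n)$, transverse to $v_n(t_n)$. The inverse of $A^{-n}\circ\chi^*$ is an iterate of $F$ read in the chart $\sigma$. It sends this hypersurface to one through $0$ which is transverse to $e_1$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{plaques}]
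Let $Q\Subset D$ be a ball and $\epsilon>0$. Let $O_Q\subset O$ be the open set of maps having a homoclinic branch $\chi'$ with $\chi'(0)\in Q$. Let $O_{Q,\epsilon}$ be the interior of the set of maps having an $\epsilon$-plaque with $\sup|\xi-b_1|<\epsilon$ for some $b\in Q$. It suffices to show that $O_{Q,\epsilon}\cap\B$ is dense in $O_Q\cap\B$. Indeed, we then let $Q$ run through a countable base and $\epsilon$ through the numbers $1/j$, and use that the points $\chi'(0)$ are dense in $S$ for generic $f$.

Let $O'\subset O_Q$ be an open set meeting $\B$, on which $b(f)=\chi'(0)\in Q$ is holomorphic. Take $f_0\in O'$, $c$ and $m$ as in Lemma \ref{trans}. For $f$ near $f_0$, the map $\sigma^{-1}\circ f^m$ embeds a piece of $C$ near $c$ onto a graph $\{x_1=\gamma(f,x')\}$ over a small polydisc, with $\gamma$ holomorphic. The orbit of $c$ under $f_0$ lies in $J$, and $J$ is lower semicontinuous. So we can assume that this piece and its first $m$ images are $\epsilon$-close to the Julia set of $f$.

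We have $\gamma(f_0,0)=0$. The function $\gamma(\cdot,0)$ is not identically zero, since $q$ is not persistently postcritical. By Hurwitz's theorem there are $f_n\to f_0$ for which $A^{-n}b(f_n)$ lies on the graph. This point is a preimage of $q$ in the chart, so $f_n\in\M\subset\B$. For $f=f_n$, the image of the graph under $A^n$ contains the graph over $\D^{k-1}$ of
$$\xi(x')=\lambda_1^n\,\gamma(f,\lambda_2^{-n}x_2,\ldots,\lambda_k^{-n}x_k).$$
It passes through $b(f_n)$ and its slope is $O(|\lambda_1/\lambda_2|^n)$. For large $n$ it is an $\epsilon$-plaque as required. For fixed $n$, the same formula gives such a plaque for all $f$ close to $f_n$. So $f_n\in O_{Q,\epsilon}$.
\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem \ref{main}]
The sets $O\cap\B$ constructed above have a dense union in $\B$, and countably many of them have the same union. So a generic $f\in\B$ satisfies Proposition \ref{general}, has a periodic point $q$ with typical eigenvalues and a twisted branch $\chi$, and satisfies Proposition \ref{plaques}. Let $h$ and $g$ be as in the statement.

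Choose a smaller polydisc $D'=rD$ on which $H=h\circ\sigma$ is defined and takes its values in a chart centered at $h(q)$. The branches of $F^{-n}$ that we use follow orbits in $J$, and $g$ is holomorphic near $h(J)$. So for $r$ small, $A^{-1}$ is $H$-holomorphic on $D'$. Replacing $\chi$ by $A^{-n}\circ\chi$, we can assume that $\chi$ takes its values in $D'$ near $0$. It is still twisted, and it is $H$-holomorphic.

The critical set of a holomorphic map is the set where it is not locally injective. Hence $h$ sends $C$, near $J$, to the critical set of $g$, which is a hypersurface. The iterates of $g$ are locally finite near $h(J)$, so they send germs of analytic sets to germs of analytic sets. Consequently, if $\Gamma$ is an $\epsilon$-plaque and $\epsilon$ is small, $h(\sigma(A^{-n}\Gamma))$ is locally analytic. Thus $\Gamma\cap D'$ is $H$-analytic. By Proposition \ref{plaques}, $x_1-b_1\in\F(D')$ for every $b\in S\cap D'$.

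Theorem \ref{local} now gives an invertible germ $\Phi_q$ at $q$ which agrees with $h$ on $J$. Replacing the target by its complex conjugate if necessary, we can assume that $\Phi_q$ is holomorphic.

1. Let $z\in J$. By Proposition \ref{general}(1), $z=f^n(z')$ for some $z'\in J$ in the domain of $\Phi_q$. Near $z'$, $f^n$ is a branched covering of a ball centered at $z$. The map $g^n\circ\Phi_q$ is constant on the fibres over the points of $J$, where it equals $h\circ f^n$. These points do not lie in a proper analytic set, so it is constant on all fibres. Hence $g^n\circ\Phi_q=\Phi_z\circ f^n$ for a holomorphic germ $\Phi_z$ at $z$, equal to $h$ on $J$. The local degrees of $f^n$ at $z'$ and of $g^n$ at $h(z')$ are equal, so $\Phi_z$ is invertible.

Since $J$ is locally a set of uniqueness, the germs $\Phi_z$ glue to a map $\Phi$ near $J$, and $\Phi\circ f=g\circ\Phi$. This map is locally invertible and injective on the compact set $J$. So it is injective near $J$.

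2. Lemma \ref{cont}(a) applies to $s=\Phi$ and $G=g^{n_0}$. So $\Phi_q$ extends to a non-constant endomorphism of $\P^k$, of some degree $e$, which we still denote by $\Phi$. It satisfies $\Phi\circ F=G\circ\Phi$. It therefore agrees with $h$ on all of $J$, and $\Phi\circ f=g\circ\Phi$. The pull-back by $\Phi$ of the equilibrium measure of $g$ is $e^k\mu$, so $J$ is the full preimage of the Julia set of $g$. The latter contains regular values of $\Phi$, and $\Phi$ is injective on $J$. Hence $e=1$.

3. A rational map is defined over a finitely generated field. Its isolated cycles, and their Jacobians, are algebraic over this field. By 1, the Jacobians of the infinitely many repelling cycles of $f$ in $J$, or their complex conjugates, are Jacobians of repelling cycles of $g$. This is incompatible with Proposition \ref{general}(4).
\end{proof}

\subsection{Examples and remarks}

\begin{example}\rm
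Let $P$ be the Chebyshev polynomial of degree $d\geq2$ with Julia set $[-2,2]$, and let $f(z)=(z_2,\ldots,z_k,P(z_1))$. Take for $V$ a large polydisc whose radii $R_1<\cdots<R_k$ are close to each other. Then $f$ is polynomial-like of topological degree $d$. Its measure is PLB because $f^k=(P,\ldots,P)$. The repelling fixed point $(2,\ldots,2)\in J$ is postcritical, so $f\in\B$. Thus, in every dimension $k\geq2$ and every topological degree $d\geq2$, there are polynomial maps which are limits of rigid polynomial-like maps with no algebraic model.
\end{example}

\begin{remark}\rm
A meagre subset of $\B$ is meagre in $\Lambda$. So a generic map of $\Lambda$ is either stable or satisfies Theorem \ref{main}. In $\End_d(\P^k)$ the second alternative is generic in a non-empty open set, since $\B$ has interior points \cite{Du}.
\end{remark}

\begin{example}\rm
The hypotheses cannot be dropped. For small $c$, the maps $(z_1^2,z_2^2+c)$ are topologically conjugate near their Julia sets, while their eigenvalues vary. These maps are stable. The maps $(z_1^2-2,z_2^2+c)$ behave in the same way and belong to $\B$, so the theorem does not hold for all bifurcating maps. It is also false for $k=1$: rational maps with an attracting cycle of non-zero multiplier form a non-empty open subset of the bifurcation locus, and all of them have non-trivial quasiconformal deformations.
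\end{example}

\begin{remark}\rm
The proof uses in an essential way that $h$ is defined on a neighbourhood of $J$, because the postcritical hypersurfaces cross each other outside $J$. We prove nothing about conjugacies defined on $J$ alone, nor about the regularity of $h$ outside $J$. We also do not know whether a generic stable map can be rigid.
\end{remark}

\small
\begin{thebibliography}{99}
\bibitem{BBD} F. Berteloot, F. Bianchi and C. Dupont, Dynamical stability and Lyapunov exponents for holomorphic endomorphisms of $\P^k$, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 51} (2018); arXiv:1403.7603.
\bibitem{Bi} F. Bianchi, Misiurewicz parameters and dynamical stability of polynomial-like maps of large topological degree, {\it Math. Ann.} {\bf 373} (2019); arXiv:1612.02760.
\bibitem{BT} F. Bianchi and J. Taflin, Bifurcations in the elementary Desboves family, {\it Proc. Amer. Math. Soc.} {\bf 145} (2017).
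\bibitem{BV} C. Bonatti and M. Viana, Lyapunov exponents with multiplicity 1 for deterministic products of matrices, {\it Ergodic Theory Dynam. Systems} {\bf 24} (2004).
\bibitem{BD} J.-Y. Briend and J. Duval, Deux caract\'erisations de la mesure d'\'equilibre d'un endomorphisme de $\mathrm P^k(\C)$, {\it Publ. Math. IH\'ES} {\bf 93} (2001).
\bibitem{BE} X. Buff and A. Epstein, From local to global analytic conjugacies, {\it Ergodic Theory Dynam. Systems} {\bf 27} (2007).
\bibitem{DS1} T.-C. Dinh and N. Sibony, Dynamique des applications d'allure polynomiale, {\it J. Math. Pures Appl.} {\bf 82} (2003); arXiv:math/0211271.
\bibitem{DS2} T.-C. Dinh and N. Sibony, Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings, in {\it Holomorphic dynamical systems}, Lecture Notes in Math. {\bf 1998}, Springer, 2010.
\bibitem{DH} A. Douady and J. H. Hubbard, On the dynamics of polynomial-like mappings, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 18} (1985).
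\bibitem{Du} R. Dujardin, Non-density of stability for holomorphic mappings on $\P^k$, {\it J. \'Ec. polytech. Math.} {\bf 4} (2017).
\bibitem{Fa} N. Fakhruddin, The algebraic dynamics of generic endomorphisms of $\P^n$, {\it Algebra Number Theory} {\bf 8} (2014); arXiv:1211.7198.
\bibitem{GTV} T. Gauthier, J. Taflin and G. Vigny, Sparsity of postcritically finite maps of $\P^k$ and beyond: a complex analytic approach, arXiv:2305.02246.
\bibitem{GT} I. Gorbovickis and J. Taflin, Independence of multipliers in several variables complex dynamics, arXiv:2411.12856.
\bibitem{Il} Yu. S. Ilyashenko, Topology of phase portraits of analytic differential equations on a complex projective plane, {\it Trudy Sem. Petrovsk.} {\bf 4} (1978).
\bibitem{MSS} R. Ma\~n\'e, P. Sad and D. Sullivan, On the dynamics of rational maps, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 16} (1983).
\bibitem{McS} C. McMullen and D. Sullivan, Quasiconformal homeomorphisms and dynamics III, {\it Adv. Math.} {\bf 135} (1998).
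\bibitem{Pa} J. Palis, A differentiable invariant of topological conjugacies and moduli of stability, {\it Ast\'erisque} {\bf 51} (1978).
\bibitem{Pr} F. Przytycki, Anosov endomorphisms, {\it Studia Math.} {\bf 58} (1976).
\bibitem{Ta} J. Taflin, Blenders near polynomial product maps of $\C^2$, {\it J. Eur. Math. Soc.} {\bf 23} (2021).
\end{thebibliography}
\end{document}
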